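\documentclass[leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\pO}{{\partial\Omega}}
\newcommand{\pD}{{\partial D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title{Laplacian determinants and boundary curvature on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We expand the determinant of the discrete Dirichlet Laplacian on the lattice points of a large planar domain with curved boundary. Corners of any angle and orientation are allowed. Earlier expansions required straight sides of rational slope. The logarithmic term is the one predicted by Cardy and Peschel. Away from resonances, the constant term consists of the zeta-regularized determinant and explicit lattice corrections. The proof follows each random walk loop to its farthest point in the direction normal to the boundary.
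\end{abstract}

\tableofcontents

\section{Introduction}

We first review the continuum problem. Let $\Omega\subset\R^2$ be a bounded domain with piecewise smooth boundary and Euler characteristic $\chi$. Denote its corners by $v_j$ and their interior angles by $\theta_j\in(0,2\pi)$. If $\lambda_k$ are the Dirichlet eigenvalues of $\Omega$, then the {\bf heat trace} $Z(t)=\sum_k e^{-t\lambda_k}$ satisfies, as $t\to0$,
\begin{equation}\label{Kac}
Z(t)=\frac{|\Omega|}{4\pi t}-\frac{|\pO|}{8\sqrt{\pi t}}+\zeta_0+O(t^{1/4}),
\end{equation}
where
\[
\zeta_0=\frac{\chi}{6}+\sum_j c(\theta_j),\qquad c(\theta)=\frac{(\pi-\theta)^2}{24\pi\theta}.
\]
This expansion goes back to Kac \cite{Kac66} and McKean--Singer \cite{MS}. In the present generality it is due to Nursultanov, Rowlett and Sher \cite[Theorem 1.2]{NRS}; see also Krusell \cite[Theorem 1]{Kr}. We have rewritten their curvature integral by the Gauss--Bonnet formula. It follows that $\zeta(s)=\sum_k\lambda_k^{-s}$ continues to the origin with $\zeta(0)=\zeta_0$. The {\bf zeta-regularized determinant} is defined by $\log\det_\zeta\Omega=-\zeta'(0)$.

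The lattice problem is the following. For $R\ge1$ and $u\in\R^2$ put
\[
D=R\Omega-u,\qquad G=D\cap\Z^2 .
\]
Let $\Delta_G$ be the matrix indexed by $G$ with entries $4$ on the diagonal, $-1$ for nearest neighbors, and $0$ otherwise. Its determinant counts spanning trees with wired boundary, and gives the partition function of the lattice Gaussian free field. Cardy and Peschel \cite{CP} predicted that the free energy of a critical planar model contains a universal multiple of $\log R$, produced by the curvature and the corners of the boundary. For $\log\det\Delta_G$ the predicted term is $-2\zeta_0\log R$.

Duplantier and David \cite{DD} treated rectangles, and Kenyon \cite{Ke} obtained the expansion for rectilinear polygons. Finski \cite{Fi} and Izyurov--Khristoforov \cite{IK} extended the theory to flat surfaces tiled by squares or triangles, and identified the constant term with the zeta-regularized determinant. Greenblatt \cite{Gr} treated integer dilates of polygons with vertices in $\Z^2$. In all these results the sides are straight and of rational slope, so the lattice boundary is periodic between corners. As far as we know, the prediction has remained open for curved boundaries, including the circle, and for sides of irrational slope. In these cases the boundary of $G$ is an irregular staircase. Lattice point counts can then fluctuate by powers of $R$, and one might expect such fluctuations to hide a logarithm.

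In this paper we prove the prediction. All unbounded fluctuations turn out to be contained in the number of vertices $\#G$.

We call a bounded domain $\Omega$ {\bf admissible} if its boundary is a finite union of disjoint Jordan curves, divided into finitely many closed regular $C^\infty$ arcs $A$, such that the curvature does not change sign on any arc and consecutive arcs meet at interior angles in $(0,2\pi)$. Only junctions with angle different from $\pi$ count as corners. Polygons, smooth convex domains and piecewise analytic domains without cusps are examples. We orient $\pO$ with $\Omega$ on its left and write $\nu$ for the outer unit normal.

Let $m(\xi)=4-2\cos\xi_1-2\cos\xi_2$. For $y\in\Z^2\setminus\{0\}$ and a unit vector $\nu$, set
\[
\alpha=\int_{[-\pi,\pi]^2}\log m(\xi)\,\frac{d\xi}{4\pi^2},\qquad
g(y)=-\int_{[-\pi,\pi]^2}\log m(\xi)\cos\ip y\xi\,\frac{d\xi}{4\pi^2},
\]
\begin{equation}\label{sigma}
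\sigma(\nu)=\frac14\sum_{y\ne0}|\ip y\nu|\,g(y)^2 .
\end{equation}
The number $\alpha$ is $4/\pi$ times Catalan's constant.

\begin{theorem}\label{thm-log}
Let $\Omega$ be admissible. Then, uniformly in $R\ge1$ and $u\in\R^2$,
\[
\log\det\Delta_G=\alpha\,\#G+R\int_\pO\sigma(\nu)\,ds-2\zeta_0\log R+O(1).
\]
\end{theorem}

The bounded term depends on the position of the rational tangent lines relative to the lattice. To describe it, let $\psi(x)=x-\lfloor x\rfloor-\frac12$, and for primitive $y\in\Z^2$ let
\begin{equation}\label{mu}
\mu(y)=\sum_{k\ge1}k\,g(ky)^2 .
\end{equation}
On an arc $A$ the angle of the unit tangent is monotone, with range $[\vartheta_A^-,\vartheta_A^+]$, say. Put $\varepsilon_A=1$ if it increases and $\varepsilon_A=-1$ otherwise. Let $I_A$ be the set of $\vartheta\in(\vartheta_A^-,\vartheta_A^+]$ which are directions of lattice vectors. For $\vartheta\in I_A$, let $y_\vartheta$ be the primitive vector in that direction, and let $q_{A,\vartheta}$ be any point of $A$ with tangent angle $\vartheta$. The series
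\[
F(R,u)=-\sum_A\varepsilon_A\sum_{\vartheta\in I_A}\mu(y_\vartheta)\,\psi\bigl(\det(Rq_{A,\vartheta}-u,\,y_\vartheta)\bigr)
\]
converges absolutely and uniformly. It vanishes for polygons.

A {\bf test line} is a line $\lambda$ with a marked point $q\in\lambda\cap\pO$ such that at least two of the following hold: $q$ is a corner; $\lambda$ is tangent to an arc at $q$; $\lambda$ is parallel to a lattice vector. A sequence of pairs $(R,u)$ with $R\to\infty$ is {\bf nonresonant} if, for every test line and every $M\ge1$,
\[
R\cdot\min\bigl\{\dist(x,R\lambda-u):x\in\Z^2,\ |x-(Rq-u)|\le M\bigr\}\longrightarrow\infty .
\]
Finally, let $W_j$ be the tangent wedge of $\Omega$ at $v_j$, with its vertex moved to the origin.

\begin{theorem}\label{thm-const}
There are an absolute constant $\kappa$ and, for each wedge $W$, a bounded $\Z^2$-periodic function $\Phi_W$ with the following property. If $\Omega$ is admissible, then along every nonresonant sequence
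\begin{align*}
\log\det\Delta_G={}&\alpha\,\#G+R\int_\pO\sigma(\nu)\,ds-2\zeta_0\log R+\log\det\nolimits_\zeta\Omega\\
&+\kappa\chi+\sum_j\Phi_{W_j}(Rv_j-u)+F(R,u)+o(1).
\end{align*}
The error also tends to zero in $L^1([0,1]^2,du)$ as $R\to\infty$.
\end{theorem}

Series for $\kappa$ and $\Phi_W$ are given in \eqref{kappa} and \eqref{Phi}. For the disc of radius $R$ centered at the origin, the theorem reads
\[
\log\det\Delta_G=\alpha\,\#G+\sum_{y\text{ primitive}}\mu(y)\Bigl(\lfloor R|y|\rfloor+\frac12\Bigr)-\frac13\log R+\mathrm{const}+o(1),
\]
provided that $R\dist(R|y|,\Z)\to\infty$ for each $y$. The sum jumps by at least $4\mu(1,0)>0$ when $R$ crosses an integer. Thus the bounded term in Theorem \ref{thm-log} need not converge.

Planar duality gives a similar statement for free boundary conditions.

\begin{corollary}\label{cor-trees}
Let $\Omega$ be admissible, simply connected and smooth. For large $R$, the number $\tau(G)$ of spanning trees of the subgraph of $\Z^2$ induced by $G$ satisfies, uniformly in $u$,
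\[
\log\tau(G)=\alpha\,\#G+R\int_\pO\Bigl(\sigma(\nu)-\frac\alpha2(|\nu_1|+|\nu_2|)\Bigr)ds-\frac13\log R+O(1).
\]
\end{corollary}

The main idea comes from the work of Tyson and Wang \cite{TW} on heat content in the Heisenberg group, which builds on van den Berg--Le Gall \cite{BLG}. They replace the event that a path leaves the domain by the event that it is outside at one particular time, when its normal component is largest. The normal displacement at that time gives the perimeter term, and the tangential displacement contributes to the curvature term. We apply this replacement to random walk loops. The farthest point of such a loop is a lattice vector, and it is piecewise constant along the boundary. The sum over starting points therefore telescopes, however irregular the staircase may be.

Several other ingredients are borrowed. Lattice and continuum determinants were compared through heat kernels and loops in \cite{IK,Gr}. Formula \eqref{sigma} rests on a combinatorial identity of Kac \cite{Kac54}. It has the form of the boundary term in the multidimensional Szeg\H o theorems of Widom \cite{Wi} and Linnik \cite{Li}, which concern nonvanishing symbols and have no logarithmic term. The curve $\Gamma$ of Section \ref{sec-geom} is a convolution of curves in the sense of Guibas, Ramshaw and Stolfi \cite{GRS}. Convex hulls of Brownian loops were related to heat traces by Goldman \cite{Go}.

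The paper is organized in three further sections. Section \ref{sec-geom} studies the set of starting points from which a fixed loop stays in $D$. Section \ref{sec-prob} reduces both theorems to three lemmas about a single loop, and Section \ref{sec-proofs} proves those lemmas. The appendix evaluates the coefficients and proves Corollary \ref{cor-trees}.

Some cases are left open. We do not treat cusps or boundaries with infinitely many inflections. Along resonant sequences we prove that the remainder is bounded, but we do not identify it. It would also be natural to consider other lattices, since Section \ref{sec-geom} makes no use of the nearest neighbor structure.

\section{Geometric preliminaries}\label{sec-geom}

From now on $\Omega$ is admissible, and $C,c$ denote positive constants depending only on $\Omega$. Since there are no cusps, $\Omega$ is a Lipschitz domain. Two points of $\pD$ at distance $d\le cR$ are joined by a boundary arc of length at most $Cd$. Away from the corners, the curvature of $\pD$ is at most $C/R$ in absolute value.

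\subsection{Erosions of a Lipschitz domain}

For a compact set $S$ containing $0$, write
\[
h_S(\nu)=\max_{y\in S}\ip y\nu,\qquad D\ominus S=\{z:z+S\subset D\}.
\]
We study the continuum and lattice remainders
\begin{align*}
\bar r_R(S)&=|D\ominus S|-|D|+\int_\pD h_S(\nu)\,ds,\\
r(\omega)&=\#\bigl(\Z^2\cap(D\ominus\omega)\bigr)-\#G+\int_\pD h_\omega(\nu)\,ds ,
\end{align*}
where $\omega\subset\Z^2$ is finite and contains $0$. The first does not depend on $u$. The second depends on both $R$ and $u$.

\begin{lemma}\label{lem-erosion}
The boundary of $D\ominus S$ is contained in at most $C$ rotated Lipschitz graphs, each with Lipschitz constant at most $C$ and diameter at most $CR$. If $S'\ni0$ is compact and at Hausdorff distance $\eta$ from $S$, then
\begin{equation}\label{crude}
|\bar r_R(S)-\bar r_R(S')|\le CR\eta,\qquad |r(\omega)-\bar r_R(\omega)|\le CR .
\end{equation}
\end{lemma}

\begin{proof}
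Each point of $D^c$ is the vertex of an open cone in $D^c$ with fixed aperture and height $cR$, whose axis belongs to a fixed finite set of directions. The closed set $(D\ominus S)^c$ is a union of translates of $D^c$, so it has the same property. No boundary point of $D\ominus S$ lies in one of these cones. Hence, in any disc of diameter less than $cR$, the boundary points with a given axis lie on a Lipschitz graph. Since $D\ominus S\subset D$, the first assertion follows.

A point of $(D\ominus S)\setminus(D\ominus S')$ is within $\eta$ of $\partial(D\ominus S)$. Such points occupy area at most $CR\eta$, and the same holds with $S$ and $S'$ exchanged. Also $|h_S-h_{S'}|\le\eta$. This gives the first estimate. The second holds because at most $CR$ unit squares centered at lattice points meet $\pD$ or $\partial(D\ominus\omega)$.
\end{proof}

\subsection{The boundary layer swept by the farthest point}

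Fix a finite set $\omega\subset\Z^2$ which contains $0$ and has diameter $\rho\ge1$. Let $K$ be its convex hull. If $K$ is a segment, we regard it as a polygon with two edges. The edge vectors of $K$ are distinct nonzero lattice vectors of total length at most $\pi\rho$. Any $N$ such vectors have total length at least $cN^{3/2}$, so $K$ has at most $C\rho^{2/3}$ edges.

Let $y(\nu)$ be the vertex of $K$ which maximizes $\ip\cdot\nu$. In case of a tie, take the vertex obtained after turning $\nu$ slightly counterclockwise. Now travel along $\pD$. At a corner, stop and turn $\nu$ from its incoming to its outgoing value, through the angle $\pi-\theta_j$. Whenever $y(\nu)$ changes, stop and slide $y$ along the edge of $K$ from its old value to its new one. For each boundary component this gives closed continuous paths $\gamma(s)\in\pD$ and $y(s)\in\partial K$. Only one of them moves at a time, and $y(s)$ always maximizes $\ip\cdot{\nu(s)}$ on $K$.

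We call each slide a {\bf jump}. It has a location $q\in\pD$ and a vector $e\in\Z^2$, the increment of $y$. Write $e=\ell(e)e'$, with $e'$ primitive and $\ell(e)$ a positive integer. The {\bf break points} are the corners and the locations of the jumps. They form a set $B$, which cuts $\pD$ into arcs $\beta_i$ on which $y$ has a constant value $y_i$. By admissibility, each edge of $K$ is traversed at most $C$ times. Therefore
\begin{equation}\label{counts}
\#B+\#\{\text{jumps}\}\le C\rho^{2/3},\qquad \sum_{\text{jumps}}\ell(e)\le\sum_{\text{jumps}}|e|\le C\rho .
\end{equation}

Let $\Gamma$ be the union of the closed curves $\gamma(s)-y(s)$. It consists of the arcs $\beta_i-y_i$ and one segment for each jump. Off $\Gamma$, let $w$ be its winding number and put
\[
f=\one_{D\ominus\omega}-w .
\]
Almost everywhere, $\one_D(z)-w(z)$ is the signed number of times that the map $(s,\tau)\mapsto\gamma(s)-\tau y(s)$, $0\le\tau\le1$, covers $z$. This description involves only boundary points within $\rho$ of $z$. It therefore also defines $\Gamma_W$, $w_W$ and $f_W$ when $D$ is replaced by a wedge $W$ with vertex $0$. In that case the map sweeps two half-strips and a family of nonoverlapping triangles, so $|f_W|\le4$. We set $f_W=0$ on $\Gamma_W$. For a half-plane, $f_W=0$.

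The next lemma says that, away from the break points, the farthest point alone decides whether $z+\omega$ stays in $D$.

\begin{lemma}\label{lem-farthest}
There are constants $C_0$ and $\epsilon_0>0$ with the following property. Suppose that $\rho\le\epsilon_0R$ and $\dist(z,B)\ge C_0\rho$. If $z$ is within $2\rho$ of an arc $\beta_i$, then this arc is unique and
\begin{equation}\label{farthest}
\one_{D\ominus\omega}(z)=\one_D(z+y_i).
\end{equation}
In all cases $f(z)=0$, provided that $z\notin\Gamma$. Similarly, $f_{W_j}$ vanishes outside the disc of radius $C_0\rho$ about $0$, for every $\rho$.
\end{lemma}

\begin{proof}
If $\dist(z,\pD)>\rho$, both $w(z)$ and $\one_{D\ominus\omega}(z)$ equal $\one_D(z)$. Suppose that $z$ is within $2\rho$ of $\beta_i$. For large $C_0$ and small $\epsilon_0$, there is a rotated square of side $10\rho$ centered at $z$ which meets $\pD$ only in $\beta_i$, and in which $D$ is the region below a graph $\xi_2=\phi(\xi_1)$.

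At every point of this graph, $y_i$ maximizes $\ip\cdot\nu$ on $\omega$. Hence, for $y\in\omega$, the function $\phi(\xi_1)-\xi_2$ does not decrease along the segment from $z+y_i$ to $z+y$. This proves \eqref{farthest}.

Next deform $y(s)$ linearly to the constant $y_i$. The points of $\Gamma$ with $|\gamma(s)-z|\le\rho$ do not move, and the others never reach $z$. Thus $w(z)$ is the winding number of $\pD-y_i$ about $z$, which is $\one_D(z+y_i)$. The argument is local and applies to a wedge as well.
\end{proof}

The winding number can be integrated exactly, and it can also be summed exactly over the lattice. The second formula below is a relative of Pick's theorem.

\begin{lemma}\label{lem-exact}
We have
\begin{equation}\label{exact-c}
\bar r_R(\omega)=\chi|K|+\int_{\R^2}f .
\end{equation}
If no lattice point lies on $\pD\cup\Gamma$, then
\begin{equation}\label{exact-d}
r(\omega)=\chi|K|+\sum_{x\in\Z^2}f(x)+\sum_{\rm jumps}\ell(e)\,\psi\bigl(\det(q,e')\bigr).
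\end{equation}
\end{lemma}

\begin{proof}
Green's formula and an integration by parts give
\[
\int w=\frac12\oint\det(\gamma-y,d\gamma-dy)=|D|-\oint\det(y,d\gamma)+\frac12\oint\det(y,dy).
\]
Here $\det(y,d\gamma)=h_\omega(\nu)\,ds$. The normal makes $\chi$ full turns in total, so $y$ goes around $\partial K$ a net total of $\chi$ times. Hence
\begin{equation}\label{mean}
\int(w-\one_D)=-\int_\pD h_\omega(\nu)\,ds+\chi|K| ,
\end{equation}
which is \eqref{exact-c}.

Consider the periodic function $P(z)=\sum_{x\in\Z^2}(w-\one_D)(z+x)$. The distributional gradient of a winding number is arclength on the curve times the left unit normal. In $\nabla P$, the contributions of $\beta_i-y_i$ and $\beta_i$ cancel, because $y_i\in\Z^2$. The segment belonging to a jump $(q,e)$ has vector $-e$. Its lattice translates cover the lines $\{z:\det(q-z,e')\in\Z\}$ exactly $\ell(e)$ times. Its contribution is therefore the singular part of the gradient of $\ell(e)\psi(\det(q-z,e'))$. The absolutely continuous parts of these gradients add up to zero, since $\sum e=0$. Thus
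\[
P(z)-\sum_{\rm jumps}\ell(e)\,\psi\bigl(\det(q-z,e')\bigr)
\]
is almost everywhere constant. As $\psi$ has mean zero, the constant is the integral \eqref{mean}. Under our hypothesis all terms are continuous at $z=0$, and evaluating there gives \eqref{exact-d}.
\end{proof}

It remains to describe $f$ near the break points. Fix a constant $C_1$ which is large compared with $C_0$. Call a break point {\bf remote} if it is farther than $C_1\rho$ from every corner. Let $U_q$ be the disc centered at $q$ with radius $C_0\rho$ if $q$ is remote, and with radius $(C_0+C_1)\rho$ if $q$ is a corner. By Lemma \ref{lem-farthest}, $f$ vanishes outside these discs. We decrease $\epsilon_0$ as needed, so that in particular the discs of distinct corners are disjoint.

\begin{lemma}\label{lem-wedge}
Suppose that $\rho\le\epsilon_0R$. Let $q$ be a corner or a remote break point, and let $q+W$ be the tangent wedge or half-plane of $D$ at $q$. Then
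\[
\int_{U_q}|f(z)-f_W(z-q)|\,dz\le C\rho^3/R .
\]
If no lattice point within $C\rho$ of $q$ is within $C\rho^2/R$ of a tangent line at $q$, then $f(x)=f_W(x-q)$ for every lattice point $x\in U_q\setminus\Gamma$.
\end{lemma}

\begin{proof}
Put $\delta=\rho^2/R$. Take an arc of $\pD$ through $q$, of length at most $C\rho$, which contains all boundary points within $\rho$ of $U_q$ and whose ends are farther than $3\rho$ from $U_q$. By the choice of $C_1$ and $\epsilon_0$, it contains no corner other than possibly $q$. Its two halves lie within $C\delta$ of the two tangent rays. Their normals are within $C\rho/R$ of the normals $\nu^\pm$ of those rays.

Let $b$ be the unit inner bisector of $W$. Within $\rho$ of $U_q$, the set $D-q$ lies between $W+C\delta b$ and $W-C\delta b$. Hence, on $U_q$, the set $(D\ominus\omega)-q$ lies between the corresponding translates of $W\ominus\omega$. The set $W\ominus\omega$ is stable under adding positive multiples of $b$. So each line parallel to $b$ meets the region between these translates in an interval of length at most $C\delta$. The two erosions therefore differ on $U_q$ by area at most $C\rho\delta$. If they differ at a lattice point $x$, then some lattice point $x+y$, $y\in\omega$, is within $C\delta$ of a tangent line.

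We turn to the winding numbers. Let $\lambda^\pm$ be the tangent lines at $q$, translated by $-y(\nu^\pm)$. If $y$ maximizes $\ip\cdot\nu$ on $K$, then
\[
0\le h_\omega(\nu^\pm)-\ip y{\nu^\pm}\le2\rho|\nu-\nu^\pm| .
\]
Thus the part of $\Gamma$ coming from the incoming half of our arc stays within $C\delta$ of $\lambda^-$, and it ends at $q-y(\nu^-)$. Similarly, the outgoing part starts at $q-y(\nu^+)$ and stays within $C\delta$ of $\lambda^+$. Between them, while $\nu$ turns at the corner, $\Gamma$ agrees with $q+\Gamma_W$. The rest of $q+\Gamma_W$ lies in $\lambda^-\cup\lambda^+$.

Close up these pieces by segments outside $U_q$. By the local description of $w$, the difference $w-w_W(\cdot-q)$ is, on $U_q$, the sum of the winding numbers of two closed curves. Each lies in a strip of width $C\delta$ about one of the lines $\lambda^\pm$, and has length at most $C\rho$ by \eqref{counts}. The winding number of such a curve vanishes off the strip. Counting crossings with lines perpendicular to the strip shows that its $L^1$ norm is at most $C\rho\delta$. Since $\lambda^\pm$ are lattice translates of the tangent lines, both assertions follow.
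\end{proof}

\section{Probabilistic preliminaries}\label{sec-prob}

All sums over $n$ run over even integers $n\ge2$. The probability that simple random walk on $\Z^2$ is back at its starting point at time $n$ is
\begin{equation}\label{pn}
p_n=\Bigl(2^{-n}\binom n{n/2}\Bigr)^2=\frac2{\pi n}\bigl(1+O(n^{-1})\bigr).
\end{equation}
Let $\omega_n$ be the set of sites visited by a uniformly chosen closed walk of length $n$ from $0$. Let $K_n$ be its convex hull and $\rho_n$ its diameter. Let $S_n$ be the range of a standard planar Brownian bridge from $0$ to $0$ on $[0,1]$, multiplied by $\sqrt{n/2}$.

We use the strong approximation of Lawler and Trujillo Ferreras \cite[Section 3]{LT}. The closed walk and the rescaled bridge can be coupled so that, outside an event of probability at most $Cn^{-10}$, their uniform distance is at most $C\log n$. Let $\eta_n$ be the Hausdorff distance between $\omega_n$ and $S_n$ in this coupling. Since $\rho_n\le n$ and the diameter of the bridge has Gaussian tails,
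\begin{equation}\label{KMT}
\E\eta_n\le C\log n,\qquad \E\rho_n^4\le Cn^2 .
\end{equation}

\subsection{First reduction: expanding in loops}

Write $\Delta_G=4(I-P_G)$, where $P_G$ is the transition matrix of the walk killed on leaving $G$. Its spectral radius is less than one. Odd powers of $P_G$ have zero trace, while $\Tr P_G^n=p_n\E\,\#(\Z^2\cap(D\ominus\omega_n))$ for even $n$. Hence
\begin{equation}\label{loops}
\log\det\Delta_G=\#G\,\log4-\sum_n\frac{p_n}n\,\E\,\#\bigl(\Z^2\cap(D\ominus\omega_n)\bigr).
\end{equation}

For primitive $y$, let $\ell_K(y)=k$ if $ky$ is an edge vector of the counterclockwise oriented boundary of $K$ with $k\ge1$, and let $\ell_K(y)=0$ if there is no such edge. We show in Section \ref{app-coeff} that
\begin{equation}\label{coeff}
\alpha=\log4-\sum_n\frac{p_n}n,\qquad
\sigma(\nu)=\sum_n\frac{p_n}n\E h_{\omega_n}(\nu),\qquad
\mu(y)=\sum_n\frac{p_n}n\E\ell_{K_n}(y).
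\end{equation}
The series converge by \eqref{pn} and \eqref{KMT}, and so does $\sum_y|y|\mu(y)$. Inserting the definition of $r$ into \eqref{loops} gives
\begin{equation}\label{red1}
\log\det\Delta_G=\alpha\,\#G+R\int_\pO\sigma(\nu)\,ds-\sum_n\frac{p_n}n\E r(\omega_n).
\end{equation}

\subsection{Second reduction: subtracting the Brownian loops}

Define
\[
Y(t)=Z(t)-\frac{|\Omega|}{4\pi t}+\frac{|\pO|}{8\sqrt{\pi t}} .
\]
This function is continuous and bounded on $(0,\infty)$, and it is $O(t^{-1/2})$ at infinity. By \eqref{Kac}, $|Y(t)-\zeta_0|\le Ct^{1/4}$ for all $t>0$.

By the Brownian bridge representation of the Dirichlet heat kernel, the heat trace of $D$ at time $n/4$ is $\E|D\ominus S_n|/(\pi n)$. The maximum of a standard one-dimensional bridge has mean $\sqrt{\pi/8}$, so $\E h_{S_n}(\nu)=\sqrt{\pi n}/4$. Therefore
\begin{equation}\label{BM}
\frac{\E\,\bar r_R(S_n)}{\pi n}=Y\Bigl(\frac n{4R^2}\Bigr).
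\end{equation}
We measure the difference between the two kinds of loops by
\[
b_n=p_n\E r(\omega_n)-2Y\Bigl(\frac n{4R^2}\Bigr).
\]

\begin{proposition}\label{prop-red2}
We have
\[
\sum_n\frac{p_n}n\E r(\omega_n)=\zeta_0\log(2R^2)+\zeta'(0)+\sum_n\frac{b_n}n+o(1),
\]
where the error is independent of $u$, is bounded for $R\ge1$, and tends to zero as $R\to\infty$.
\end{proposition}

\begin{proof}
Put $\tilde Y=Y-\zeta_0\one_{(0,1]}$, and let $\gamma_E$ be Euler's constant. The Mellin formula $\zeta(s)=\Gamma(s)^{-1}\int_0^\infty t^{s-1}Z(t)\,dt$, in which $\Gamma$ is the gamma function, gives
\[
\zeta'(0)=\gamma_E\zeta_0+\int_0^\infty\tilde Y(t)\,\frac{dt}t .
\]
With $n=2k$,
\[
\sum_n\frac2nY\Bigl(\frac n{4R^2}\Bigr)=\zeta_0\sum_{k\le2R^2}\frac1k+\sum_{k\ge1}\frac1k\tilde Y\Bigl(\frac k{2R^2}\Bigr).
\]
The harmonic sum is $\log(2R^2)+\gamma_E+o(1)$. The last sum is a Riemann sum for $\int\tilde Y\,dt/t$. It converges to that integral, because the integrand is piecewise continuous, is $O(t^{-3/4})$ at zero, and is $O(t^{-3/2})$ at infinity.
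\end{proof}

\subsection{Third reduction: estimates for a single loop}

We now control $b_n$ by means of three deterministic lemmas. For $\omega$, $K$ and $\rho$ as in Section \ref{sec-geom}, define
\begin{align*}
\bar r_\infty(\omega)&=\chi|K|+\sum_j\int f_{W_j},\\
\varphi_W(z,\omega)&=\sum_{x\in\Z^2}f_W(x-z)+\sum_{\text{jumps of }W}\ell(e)\,\psi\bigl(\det(z,e')\bigr),\\
T(\omega)&=\sum_A\varepsilon_A\sum_{\vartheta\in I_A}\ell_K(y_\vartheta)\,\psi\bigl(\det(Rq_{A,\vartheta}-u,\,y_\vartheta)\bigr).
\end{align*}
The function $\varphi_W$ is $\Z^2$-periodic in $z$, and $|T(\omega)|\le C\rho$. The lemmas are proved in Section \ref{sec-proofs}.

\begin{lemma}\label{lem-I}
For all $R\ge1$, $u$, $z$ and $j$,
\[
|r(\omega)-\bar r_R(\omega)|\le C\rho^{5/3},\qquad
\Bigl|\varphi_{W_j}(z,\omega)-\int f_{W_j}\Bigr|\le C\rho^{5/3}.
\]
\end{lemma}

\begin{lemma}\label{lem-II}
For all $R\ge1$, we have $|\bar r_R(\omega)-\bar r_\infty(\omega)|\le C\rho^{11/3}/R$.
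\end{lemma}

\begin{lemma}\label{lem-III}
Fix $\omega$. For all but finitely many terms of a nonresonant sequence,
\begin{equation}\label{III}
r(\omega)=\chi|K|+\sum_j\varphi_{W_j}(Rv_j-u,\omega)+T(\omega).
\end{equation}
\end{lemma}

The bound in Lemma \ref{lem-I} does not grow with $R$, although the boundary layer has length of order $R$. This is what makes the logarithmic term visible.

\begin{proposition}\label{prop-bn}
For all even $n\ge2$, all $R\ge1$ and all $u$,
\begin{equation}\label{bn}
|p_n\E\,\bar r_\infty(\omega_n)-2\zeta_0|\le Cn^{-1/14},\qquad |b_n|\le Cn^{-1/14}.
\end{equation}
\end{proposition}

\begin{proof}
Combining \eqref{crude}, \eqref{pn}, \eqref{KMT} and \eqref{BM}, we get for every $R\ge1$
\begin{equation}\label{long}
|b_n|+\Bigl|p_n\E\,\bar r_R(\omega_n)-2Y\Bigl(\frac n{4R^2}\Bigr)\Bigr|\le\frac{CR\log n}n .
\end{equation}
Lemmas \ref{lem-I} and \ref{lem-II}, with \eqref{pn} and \eqref{KMT}, give
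\begin{equation}\label{short}
p_n\E|r(\omega_n)-\bar r_R(\omega_n)|\le Cn^{-1/6},\qquad
p_n\E|\bar r_R(\omega_n)-\bar r_\infty(\omega_n)|\le\frac{Cn^{5/6}}R .
\end{equation}
The first quantity in \eqref{bn} does not depend on $R$, so we may estimate it with $R=n^{10/11}$. By \eqref{long}, \eqref{short} and the bound on $Y-\zeta_0$, it is at most
\[
C\bigl(n^{-1/11}\log n+n^{-5/66}+n^{-9/44}\bigr)\le Cn^{-1/14}.
\]

For $R\le n^{10/11}$, the bound on $b_n$ follows from \eqref{long}. For $R>n^{10/11}$, it follows from \eqref{short}, the first part of \eqref{bn}, and $|Y(n/4R^2)-\zeta_0|\le Cn^{-9/44}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-log}]
By \eqref{bn}, the series $\sum b_n/n$ is bounded uniformly in $R$ and $u$. Now combine \eqref{red1} with Proposition \ref{prop-red2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-const}]
For a wedge $W$ of angle $\theta$, define
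\begin{align}
\kappa&=-\frac{\log2}6-\sum_n\frac1n\Bigl(p_n\E|K_n|-\frac13\Bigr),\label{kappa}\\
\Phi_W(z)&=-c(\theta)\log2-\sum_n\frac1n\bigl(p_n\E\varphi_W(z,\omega_n)-2c(\theta)\bigr).\label{Phi}
\end{align}
The first estimate in \eqref{bn}, applied to a disc, shows that the terms of \eqref{kappa} are $O(n^{-15/14})$. Apply the same estimate to a simply connected admissible domain with a single corner, whose tangent wedge is $W$, and subtract the estimate for the disc. Together with Lemma \ref{lem-I}, this gives the same bound for the terms of \eqref{Phi}, uniformly in $z$. So both series converge, and $\Phi_W$ is bounded and periodic.

Put
\[
\tilde b_n=\chi\Bigl(p_n\E|K_n|-\frac13\Bigr)+\sum_j\bigl(p_n\E\varphi_{W_j}(Rv_j-u,\omega_n)-2c(\theta_j)\bigr)+p_n\E T(\omega_n).
\]
Then $|\tilde b_n|\le Cn^{-1/14}$. By \eqref{coeff}, \eqref{kappa} and \eqref{Phi},
\[
-\zeta_0\log2-\sum_n\frac{\tilde b_n}n=\kappa\chi+\sum_j\Phi_{W_j}(Rv_j-u)+F(R,u).
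\]
For fixed $n$ there are only finitely many closed walks, and $Y(n/4R^2)\to\zeta_0$. Hence Lemma \ref{lem-III} gives $b_n-\tilde b_n\to0$ along a nonresonant sequence. By dominated convergence, $\sum(b_n-\tilde b_n)/n\to0$. The expansion now follows from \eqref{red1} and Proposition \ref{prop-red2}.

For the last assertion, note that nonresonance amounts to countably many conditions. Indeed, there are countably many lines involved, and for a line parallel to a lattice vector the condition is independent of the marked point. For a fixed test line and fixed $M$, the minimum in the definition is at most $R^{-1/2}$ on a set of $u\in[0,1]^2$ of measure $O(R^{-1/2})$. If $\sum R_k^{-1/2}<\infty$, the Borel--Cantelli lemma shows that $(R_k,u)$ is nonresonant for almost every $u$. The error is bounded by Theorem \ref{thm-log}, so it tends to zero in $L^1$ along such a sequence. Every sequence tending to infinity has a subsequence of this kind.
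\end{proof}

\section{Proofs of the lemmas}\label{sec-proofs}

Call $u$ {\bf generic} if no lattice point lies on $\pD\cup\Gamma$. For fixed $R$ and $\omega$, almost every $u$ is generic.

\subsection{Proof of Lemma \ref{lem-I}}

If $\rho>\epsilon_0R$, the first estimate follows from \eqref{crude}. Assume that $\rho\le\epsilon_0R$.

\medskip\noindent{\bf Step 1:} Suppose that $u$ is generic. By Lemma \ref{lem-exact} and \eqref{counts},
\[
|r(\omega)-\bar r_R(\omega)|\le C\rho+\sum_Q\operatorname*{osc}_Q f ,
\]
where $Q$ runs over the unit squares centered at lattice points. By Lemma \ref{lem-farthest}, only squares within $C_0\rho$ of $B$ contribute. We estimate the two terms of $f$ separately on these squares.

The function $\one_{D\ominus\omega}$ has oscillation at most one, and is constant on $Q$ unless $Q$ meets $\partial(D\ominus\omega)$. By Lemma \ref{lem-erosion}, this happens for at most $C\rho$ squares near each break point. The total contribution is at most $C\rho^{5/3}$.

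For $w$, consider the segments of $\Gamma$ and the translates $\beta_i-y_i$, keeping only the parts of $\beta_i$ within $(C_0+3)\rho$ of $B$. By \eqref{counts}, these can be covered by at most $C\rho^{2/3}$ pieces of $\Gamma$, each of length at most $C\rho$. Each piece meets at most $C\rho$ squares. By admissibility, a piece crosses a transversal segment at most $C$ times, so it adds at most $C$ to the oscillation of $w$ on any square. The total contribution is again at most $C\rho^{5/3}$.

The same count applies to a wedge. There $\partial(W\ominus\omega)$ is a Lipschitz graph and $|f_W|\le4$, so no genericity is needed. This proves the second estimate of the lemma for every $z$ and $\rho$.

\medskip\noindent{\bf Step 2:} Let $u$ be arbitrary. We claim that, for $u'$ sufficiently close to $u$,
\begin{equation}\label{shift}
\bigl|\,r(\omega)|_{u'}-r(\omega)|_u\,\bigr|\le C\rho^{5/3}.
\end{equation}
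We also claim that the difference is zero if no lattice point of $\pD$ is within $(C_0+3)\rho$ of $B$.

Let $X$ be the set of lattice points which enter the domain when $u$ is replaced by $u'$. For $u'$ close to $u$, no lattice point leaves, and $X\subset\pD$. We must estimate the change in $\sum_x\Psi(x)$, where $\Psi=\one_D-\one_{D\ominus\omega}$. The value $\Psi(x)$ can change only if $x+\omega$ meets $X$.

Suppose that $x$ is within $\rho$ of $\beta_i$ and farther than $(C_0+1)\rho$ from $B$. By \eqref{farthest}, the change at $x$ is $\one_X(x)-\one_X(x+y_i)$. Thus a point $x'\in X\cap\beta_i$ farther than $(C_0+3)\rho$ from $B$ contributes $+1$ at $x'$ and $-1$ at $x'-y_i$. These contributions cancel.

Every other contribution involves a point of $X$ within $(C_0+3)\rho$ of $B$. This proves the second claim. There are at most $C\rho^{5/3}$ such points of $X$. The lattice points within $(C_0+1)\rho$ of $B$ at which $\Psi$ changes lie on $\pD\cup\partial(D\ominus\omega)$, and by Lemma \ref{lem-erosion} there are at most $C\rho^{5/3}$ of them. This proves \eqref{shift}. Taking $u'$ generic and using Step 1 completes the proof. \qed

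\subsection{Proof of Lemma \ref{lem-II}}

Suppose first that $\rho>\epsilon_0R$. Then $|\bar r_R(\omega)|\le C(R^2+R\rho)\le C\rho^2$. Also $|\bar r_\infty(\omega)|\le C\rho^2$, because $f_{W_j}$ is bounded and supported in a disc of radius $C_0\rho$. Since $\rho^2\le C\rho^3/R$, the estimate follows.

Now let $\rho\le\epsilon_0R$, and write $z_j=Rv_j-u$. The function $f$ vanishes outside the discs $U_q$. The discs $U_{z_j}$ are disjoint, and $f_{W_j}(\cdot-z_j)$ vanishes outside $U_{z_j}$. By \eqref{exact-c},
\[
|\bar r_R(\omega)-\bar r_\infty(\omega)|\le\sum_j\int_{U_{z_j}}|f-f_{W_j}(\cdot-z_j)|+\sum_{q\text{ remote}}\int_{U_q}|f| .
\]
At a remote point $W$ is a half-plane and $f_W=0$. So Lemma \ref{lem-wedge} bounds each integral by $C\rho^3/R$. By \eqref{counts} there are at most $C\rho^{2/3}$ of them. \qed

\subsection{Proof of Lemma \ref{lem-III}}

With $\omega$ fixed, the break points are $Rq-u$, where $q$ runs over a fixed finite subset of $\pO$. For large $R$, the discs about them are disjoint, and those which are not corners are remote. The tangent lines at these points come from test lines, since at a break point other than a corner the tangent is parallel to an edge of $K$. The lines through the corners parallel to the edges of $K$ also come from test lines.

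By nonresonance, the following statements therefore hold for all but finitely many terms of the sequence.
\begin{itemize}
\item[(1)] The hypothesis of the second part of Lemma \ref{lem-wedge} holds at every break point.
\item[(2)] No lattice point of $\pD$ is within $(C_0+3)\rho$ of $B$.
\item[(3)] For every jump, $\det(q,e')\notin\Z$. The same holds for every jump of a tangent wedge placed at its corner.
\end{itemize}
By (2) and Step 2 above, the left side of \eqref{III} is constant near $u$. By (1) and (3), the right side is continuous at $u$. The three statements persist under small changes of $u$, so we may assume that $u$ is generic.

Apply \eqref{exact-d}. By (1) and Lemma \ref{lem-wedge},
\[
\sum_xf(x)=\sum_j\sum_xf_{W_j}\bigl(x-(Rv_j-u)\bigr).
\]
Adding the terms from the jumps made while $\nu$ turns at the corners gives $\sum_j\varphi_{W_j}(Rv_j-u,\omega)$.

The remaining jumps occur along the arcs $A$. By our rule for ties, there is one for each $\vartheta\in I_A$ with $\ell_K(y_\vartheta)>0$, and its vector is $e=\varepsilon_A\ell_K(y_\vartheta)y_\vartheta$. The points of $A$ with tangent angle $\vartheta$ form a point or a segment parallel to $y_\vartheta$, so we may evaluate the determinant at $Rq_{A,\vartheta}-u$. Since $\psi$ is odd off the integers, these jumps contribute $T(\omega)$. \qed

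\appendix
\section{Appendix}

\subsection{Proof of equation \eqref{coeff}}\label{app-coeff}

Let $X_k$ be simple random walk started at $0$, and let $p_k(y)=\mathbb P(X_k=y)$. Expand $\log m(\xi)=\log4-\sum_{k\ge1}(1-m(\xi)/4)^k/k$. The series converges in $L^1$ by dominated convergence. Taking Fourier coefficients gives the formula for $\alpha$, as well as
\[
g(y)=\sum_{k\ge1}\frac{p_k(y)}k,\qquad y\ne0 .
\]

Kac's identity \cite{Kac54} says that the partial sums $s_k$ of exchangeable integrable random variables satisfy $\E\max(0,s_1,\dots,s_n)=\sum_{k=1}^n\E s_k^+/k$. The steps of the walk remain exchangeable given $X_n=0$. Hence
\[
\sum_n\frac{p_n}n\E h_{\omega_n}(\nu)=\sum_{y\ne0}\ip y\nu^+\sum_{k,l\ge1}\frac{p_k(y)p_l(y)}{k(k+l)}
=\frac12\sum_{y\ne0}\ip y\nu^+g(y)^2=\sigma(\nu).
\]
In the second equality we symmetrized in $k$ and $l$.

Finally, let $\tilde\mu(y)$ denote the last series in \eqref{coeff}. It is even in $y$, because $\omega_n$ and $-\omega_n$ have the same law. The width of a convex lattice polygon is
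\[
h_K(\nu)+h_K(-\nu)=\frac12\sum_{y\text{ primitive}}\ell_K(y)\,|\ip y\nu| .
\]
Therefore $\sigma(\nu)=\frac14\sum_{y\text{ primitive}}\tilde\mu(y)|\ip y\nu|$. By \eqref{sigma} and \eqref{mu}, the same identity holds with $\mu$ in place of $\tilde\mu$. Comparing the jumps of the angular derivative of $\sigma$ at a direction perpendicular to $y$ gives $\tilde\mu(y)=\mu(y)$. \qed

\subsection{Proof of Corollary \ref{cor-trees}}

Each point of $D$ lies in an open disc of radius $cR$ contained in $D$. Each point of $D^c$ lies in a closed disc of radius $cR$ contained in $D^c$. From a lattice point in such a disc, one can reach a lattice point nearest to the center by nearest neighbor steps which decrease the distance to the center. For large $R$, the points at distance more than $2$ from $\pD$ form one connected set inside $D$ and one outside. It follows that both $G$ and $\Z^2\setminus G$ are connected.

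No cycle in $G$ can therefore surround a point of $\Z^2\setminus G$. So the bounded faces of the graph are exactly the unit squares with all four vertices in $G$. With $H=\{0,1\}^2$, they are indexed by $G^*=\Z^2\cap(D\ominus H)$. Planar duality and the matrix-tree theorem give $\tau(G)=\det\Delta_{G^*}$.

For $x\in\Z^2$, the inclusion $x+\omega\subset G^*$ is equivalent to $x\in D\ominus(\omega+H)$. Also $h_{\omega+H}=h_\omega+h_H$. The loop expansion for $G^*$ thus yields
\[
\log\tau(G)=\alpha\,\#G+R\int_\pO(\sigma-\alpha h_H)(\nu)\,ds+r(H)\log4-\sum_n\frac{p_n}n\E r(\omega_n+H).
\]
Since $\int_\pO\nu\,ds=0$, we may replace $h_H(\nu)$ by $\frac12(|\nu_1|+|\nu_2|)$ in the integral. Lemmas \ref{lem-I} and \ref{lem-II} give $r(H)=O(1)$. The proof of Proposition \ref{prop-bn} uses only \eqref{KMT} about the random set, and these bounds also hold for $\omega_n+H$. As in Proposition \ref{prop-red2}, the last series is therefore $2\zeta_0\log R+O(1)$, with $\zeta_0=1/6$. \qed

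\end{document}
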